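\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\cov}{\mathcal N}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Carleson's problem on symmetric spaces]{Pointwise convergence to initial data for the Schr\"odinger equation on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathbb X$ be a symmetric space of noncompact type, of dimension $n$ and any rank. We prove that solutions of the Schr\"odinger equation on $\mathbb X$ converge a.e.\ to their initial data in $H^s$ when $s>\frac{n}{2(n+1)}$, the critical exponent of $\R^n$. We then show that curvature changes the critical exponent: on the hyperbolic plane it is at least $4/15$ and strictly smaller than the Euclidean value $1/3$. As tools, we obtain a variable coefficient form of the Du--Zhang inequality and a power improvement of its trilinear part.
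\end{abstract}

\maketitle

\section{Introduction}

Whether the solution of an evolution equation tends to its initial datum almost everywhere has recently been investigated in several non-Euclidean settings. On symmetric spaces of noncompact type, Bruno and Papageorgiou~\cite{BP} answered this question for the heat equation and two related problems with positive kernels, and their answer has the same form as in $\R^n$. Here we study the Schr\"odinger equation, for which the question is known as Carleson's problem. We find that the answer need not be the Euclidean one.

Let $M$ be a complete Riemannian manifold of dimension $n\ge2$, let $\Delta$ be its nonnegative Laplace--Beltrami operator, and put $H^s=(1+\Delta)^{-s/2}L^2(M)$. The solution of
\[
i\partial_tu=\Delta u,\qquad u(\,\cdot\,,0)=f
\]
is $u(\,\cdot\,,t)=\e^{-it\Delta}f$. Denote by $s_c(M)$ the infimum of those $s\geq 0$ such that, for every $f\in H^s$ and a suitable choice of representatives, $u(x,t)\to f(x)$ as $t\to0^+$ for a.e.\ $x$. On symmetric spaces our results are the following.

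\begin{theorem}\label{intro}
\begin{enumerate}
\item[(i)] If $\mathbb X$ is a symmetric space of noncompact type of dimension $n$, then $s_c(\mathbb X)\le \frac n{2(n+1)}$.
\item[(ii)] On the hyperbolic plane, $\frac4{15}\le s_c(\HH^2)<\frac13$.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} below is a fuller statement, which covers other manifolds too. On the line the critical exponent is $1/4$ \cite{Ca,DK}. The equality $s_c(\R^n)=\frac n{2(n+1)}$ is due to Bourgain~\cite{B16}, Du, Guth and Li~\cite{DGL}, and Du and Zhang~\cite{DZ}; convergence at the endpoint is the subject of the preprints~\cite{OA}. Much less was known in negative curvature, see the discussion in~\cite{D3}. The best sufficient conditions we know of are $s>1/2$ on $\HH^n$, by Wang and Zhang~\cite{WZ}, and $s\ge1/2$ on $\HH^2$, by Dewan~\cite{D2}. For radial data in rank one the exponent is $1/4$ \cite{D1}. By (ii), the critical exponent of $\HH^2$ is neither the Euclidean one nor the radial one. We do not determine its value, and our gap below $1/3$ is not explicit. Nor do we decide whether the inequality in (i) is strict for $n\ge3$.

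Curvature matters because a wave of frequency $\lambda$ covers a unit distance in time $1/\lambda$. Bourgain's example lives near a tilted plane of $\R^2\times\R$, which contains lines in many directions, and $\HH^2\times\R$ has no tilted totally geodesic surfaces. A similar principle underlies Sogge's work on Nikodym sets~\cite{So}. To exploit it we must show that the Du--Zhang inequality can be nearly sharp only if many wave packets are almost filled by the set on which the solution is measured. This follows from a trilinear estimate, Proposition~\ref{tri}, which rests on the projection theorem of Bourgain~\cite{B10} and He~\cite{He} and may be useful elsewhere.

The paper is organized as follows. Section~\ref{s:sym} contains the notation and a local smoothing estimate. In Section~\ref{s:cauchy} we reduce matters to oscillatory integrals, whose phases belong to a class studied in Section~\ref{s:class}. Section~\ref{s:weighted} extends the Du--Zhang inequality to this class, and Section~\ref{s:tri} improves its trilinear part. Hyperbolic geometry enters in Section~\ref{s:hyp}. In Section~\ref{s:pc} we prove the convergence and divergence results and transfer them to the distinguished Laplacian.

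\section{Analysis on symmetric spaces}\label{s:sym}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Implicit constants may depend on small parameters such as $\eta$ and $\kappa$, but a constant $C$ in an exponent never does. We denote by $\cov_s(P)$ the least number of balls of radius $s$ which cover $P$, and by $\pi_V$ the orthogonal projection onto $V^\perp$.

For $0<h\le1$, we say that $f\in L^2(M)$ has \emph{frequency} $1/h$ if its spectral support with respect to $h^2\Delta$ lies in $[\frac1{100},\frac1{25}]$. We say that $M$ has the \emph{local smoothing property} if, for every compact $U\subset M$, every $\eta>0$ and all such $f$,
\begin{equation}\label{LS}
\int_0^1\|\e^{-it\Delta}f\|_{L^2(U)}^2\,\dd t\lesssim h^{1-\eta}\|f\|_2^2.
\end{equation}
The next lemma is a standard commutator estimate, cf.~\cite{Doi,WZ}.

\begin{lemma}\label{smoothing}
Symmetric spaces of noncompact type satisfy \eqref{LS}, even with $\eta=0$.
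\end{lemma}

\begin{proof}
Let $r$ be the distance to the origin and $a=(1+r^2)^{1/2}$. Since the curvature is nonpositive, $\Hess(r^2/2)\ge g$, whence $\Hess a\ge a^{-3}g$. In terms of the positive roots and the Cartan projection $x\mapsto x^+$, which is Lipschitz,
\[
-\Delta(r^2/2)=\operatorname{rank}\mathbb X+\sum\nolimits_{\alpha>0}m_\alpha\langle\alpha,x^+\rangle\coth\langle\alpha,x^+\rangle .
\]
Hence $\nabla a$, $\Hess a$ and $\nabla\Delta a$ are bounded. For $u=\e^{-it\Delta}f$,
\[
\frac{\dd}{\dd t}\operatorname{Im}\int\bar u\,\langle\nabla a,\nabla u\rangle=2\int\Hess a(\nabla u,\nabla\bar u)-\operatorname{Re}\int\bar u\,\langle\nabla\Delta a,\nabla u\rangle .
\]
This gives $\int_0^1\|\chi\nabla u\|_2^2\,\dd t\lesssim h^{-1}\|f\|_2^2$ for real $\chi\in C_c^\infty$. The solution $v=\Delta^{-1}u$ satisfies the same bound with $h^3$ in place of $h^{-1}$. It remains to integrate in time the inequality
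$\|\chi u\|_2^2=\int\langle\nabla v,\nabla(\chi^2\bar u)\rangle\lesssim\|\chi\nabla v\|_2(\|\chi\nabla u\|_2+\|u\|_2)$.
\end{proof}

\section{The Cauchy problem for short times}\label{s:cauchy}

Fix a point of $M$ and coordinates centered there with $g(0)=I$. On a surface of curvature $-1$ we use the Klein disc. Modify $g$ outside a small ball $B_0$, so that it is close to $I$ on $\R^n$ and equal to $I$ at infinity. Put $\Omega=[-1,1]^n$. If $t_0$ is small, the problem
\[
\partial_t\varphi+g^{jk}\partial_j\varphi\,\partial_k\varphi=0,\qquad\varphi(x,0,\xi)=x\cdot\xi
\]
has a smooth solution for $x\in\R^n$, $|t|\le2t_0$, $\xi\in4\Omega$. The curve
\begin{equation}\label{ray}
\ell_{y,\xi}=\{(x,t):|t|\le 2t_0,\ \partial_\xi\varphi(x,t,\xi)=y\}
\end{equation}
is the graph of the geodesic with initial point $y$ and initial velocity $2g^{-1}\xi$. We take $t_0$ much smaller than the radius of $B_0$.

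Let $\mathcal A=\{\frac1{20}\le|\xi|\le\frac14\}$. We use the WKB parametrix of \cite[Proposition 2.1 and Lemma 2.7]{BGT}. There are a cutoff $\chi\in C_c^\infty(B_0)$ and amplitudes $a_h$, bounded in $C^\infty$ and vanishing for $\xi\notin\mathcal A$, such that
\begin{equation}\label{wkb}
\e^{-iht\Delta}f(x)=h^{-n}\int\e^{i\varphi(x,t,\xi)/h}a_h(x,t,\xi)\,\widehat{\chi f}(\xi/h)\,\dd\xi+O(h\|f\|_2)
\end{equation}
for $|x|,|t|\le t_0/2$ and $f$ of frequency $1/h$. Compactness of $M$, assumed in \cite{BGT}, is not needed here. Indeed, by finite propagation speed a smooth spectral cutoff $\psi(h^2\Delta)$ is determined locally by the metric up to $O(h^\infty)$. The contribution of $(1-\chi)f$ is $O(h^\infty)$ by duality, because the parametrix for data supported in $\{|x|\le t_0\}$ stays in the set where $\chi=1$.

Set $R=t_0/h$, $z=(x,t)$, $\Phi(z,\xi)=h^{-1}\varphi(hz,\xi)$ and
\begin{equation}\label{T}
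Tf(z)=\int\e^{i\Phi(z,\xi)}f(\xi)\,\dd\xi .
\end{equation}
A set $X\subset B(0,R)\subset\R^{n+1}$ is a \emph{graph} if the $x$-coordinates of distinct points of $X$ are at distance at least $1$. The following plays the role of Lee's time localization~\cite{Lee}.

\begin{proposition}\label{reduction}
Suppose that $s\ge 0$ and that $\sum_{z\in X}|Tf(z)|^2\lesssim R^{2s}\|f\|_2^2$ for all graphs $X$ and all $f\in L^2(\mathcal A)$. Let $U=\{|x|<t_0/2\}$. Then, for $f\in L^2(M)$ of frequency $1/h$ with $h$ small,
\[
\Big\|\sup_{0\le t\le1}|\e^{-it\Delta}f|\Big\|_{L^2(U)}\lesssim h^{-s-1/2}\|f\|_2 .
\]
If \eqref{LS} holds, then $1/2$ may be replaced by any $\eta>0$.
\end{proposition}

\begin{proof}
Expanding $a_h$ in a Fourier series in $(x,t)$, we write the integral in \eqref{wkb} as a rapidly convergent sum of unimodular multiples of operators \eqref{T}. For each of them choose a point of maximum above each unit cube of $\R^n$. These points form $O(1)$ graphs. Hence, if $I$ is an interval of length $t_0h/2$ and we apply \eqref{wkb} to the datum $u(\,\cdot\,,t')$ with $t'\in I$, we get
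\[
\int_U\sup_{t\in I}|u|^2\lesssim h^{-2s}\|\chi u(\,\cdot\,,t')\|_2^2+h^2\|f\|_2^2 .
\]
Average over $t'\in I$ and sum over $O(1/h)$ intervals.
\end{proof}

\section{A suitable class of phases}\label{s:class}

\begin{definition}
A smooth real function $\Phi(z,\xi)$ on $(\R^n\times(-2R,2R))\times4\Omega$ is an \emph{$R$-phase} if
\begin{itemize}
\item[(P1)] $|\partial_z^\alpha\partial_\xi^\beta\Phi|\le C_{\alpha\beta}R^{1-|\alpha|}$ whenever $|\alpha|\ge1$;
\item[(P2)] $|\det\partial_x\partial_\xi\Phi|\gtrsim1$;
\item[(P3)] if $V(z,\xi)=(v(z,\xi),1)$ is defined by $\sum_kV_k\partial_{z_k}\partial_\xi\Phi=0$, then the matrix $\sum_kV_k\partial_{z_k}\partial_\xi^2\Phi$ is definite, with eigenvalues $\gtrsim1$ in modulus.
\end{itemize}
\end{definition}

The phase of Section~\ref{s:cauchy} is an $R$-phase for small $t_0$, since at $t=0$ the matrices in (P2) and (P3) are $I$ and $-2g^{-1}$. Until the end of Section~\ref{s:tri}, $\Phi$ is any $R$-phase, $T$ is given by \eqref{T}, and $\supp f\subset\Omega$. All estimates depend on $\Phi$ only through the constants in (P1)--(P3). We write $\Err$ for a term which is $O_N(R^{-N})\|f\|_2^2$ for every $N$. An \emph{$\varepsilon$-cap} is a cube $\xi_0+\varepsilon\Omega$ with $\xi_0\in\Omega$ and $0<\varepsilon\le1$.

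By (P2) and (P3), $\xi\mapsto v(z,\xi)$ is a local diffeomorphism with uniform bounds, and $\xi\mapsto\partial_z\Phi(z,\xi)$ parametrizes a hypersurface with normal $V$ and definite second fundamental form. Also, $\Phi(z_0+\cdot\,,\xi)$ is an $r$-phase if the time coordinate of $z_0$ is at most $2R-2r$ in modulus.

\subsection{Local energies}
Define
\[
g_z[f](y)=\int\e^{i\Phi(z,\xi)+iy\cdot\xi}f(\xi)\,\dd\xi,\qquad E_s[f](z)=\int_{|y|\le s}|g_z[f](y)|^2\,\dd y .
\]
Then $Tf(z)=g_z[f](0)$ and $E_s[f](z)\lesssim\|f\|_2^2$.

\begin{lemma}\label{energy}
Suppose $\eta>0$, $R^{-1}\le\varepsilon\le1$ and $s\ge R^\eta/\varepsilon$.
\begin{itemize}
\item[(i)] If $f$ is supported in an $\varepsilon$-cap containing $\xi_0$, $|z-z'|\lesssim s/\varepsilon$, and $y_0=\partial_\xi\Phi(z',\xi_0)-\partial_\xi\Phi(z,\xi_0)$, then
\[
\varepsilon^{-n}|Tf(z')|^2+E_s[f](z')\lesssim\int_{B(y_0,Cs)}|g_z[f]|^2+\Err .
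\]
\item[(ii)] If $m_k$ are $O(R^C)$ functions with boundedly overlapping supports in $3\Omega$, and $|\partial^\beta m_k|\lesssim\varepsilon^{-|\beta|}$, then $\sum_kE_s[m_kf](z)\lesssim E_{2s}[f](z)+\Err$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function adapted to the cap and equal to $1$ on it, and let $\psi(\xi)=\Phi(z',\xi)-\Phi(z,\xi)-y_0\cdot\xi$. Then $g_{z'}[f](y)=(k*g_z[f])(y+y_0)$, where $\hat k=\chi\e^{i\psi}$. On $\supp\chi$ the gradient of $\psi$ is $O(s)$ and its higher derivatives are $O(s/\varepsilon)$. Integration by parts gives $|k(y)|\lesssim_N\varepsilon^n(\varepsilon|y|)^{-N}$ for $|y|\ge Cs$. Since $\|\hat k\|_\infty\lesssim1$ and $\|k\|_2^2\lesssim\varepsilon^n$, (i) follows. For (ii), the kernel of $m_k$ is negligible outside $B(0,s)$, so we may restrict $g_z[f]$ to $B(0,2s)$ and use Plancherel's theorem.
\end{proof}

In particular, taking $\varepsilon=1$, for $s\ge R^\eta$ we have
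\begin{equation}\label{near}
|Tf(z')|^2+E_s[f](z')\lesssim E_{Cs}[f](z)+\Err\qquad\text{if }|z-z'|\lesssim s .
\end{equation}
Next let $L\ge R^\eta$ and $L^2\le s\le R/L^2$. Let $f$ be supported in an $L^{-1}$-cap containing $\xi_0$, with $\|f\|_2\lesssim1$. If $P\subset B(z,CLs)$ and $E_s[f]\ge a\ge R^{-C}$ on $P$, then
\begin{equation}\label{proj}
\cov_s(\pi_{V(z,\xi_0)}P)\lesssim E_{C'Ls}[f](z)/a .
\end{equation}
Indeed, for $z'\in P$ the ball in (i) carries mass $\gtrsim a$. Its center is $\partial_z\partial_\xi\Phi(z,\xi_0)(z'-z)+O(s)$, and this linear map kills $V(z,\xi_0)$ and is bi-Lipschitz on the orthogonal complement.

We call $f_0,\dots,f_n$, or their supports, \emph{$A$-transversal at $z$} if
\[
|\det(V(z,\xi_0),\dots,V(z,\xi_n))|\ge1/A\qquad\text{for all }\xi_i\in\supp f_i ,
\]
where $A\ge1$. We need a local form of the multilinear restriction estimate~\cite{BCT}. The proof follows the idea of~\cite{Gu}.

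\begin{lemma}\label{multi}
Suppose $R^{2\eta}\le s\le r\le R$ and $Y\subset B(z_0,r)$. Let $f_0,\dots,f_n$ be $A$-transversal at each point of $Y$, with $\|f_i\|_2\lesssim1$ and $E_s[f_i]\ge a_i\ge R^{-C}$ on $Y$. Then
\[
\cov_s(Y)^n\prod\nolimits_ia_i\lesssim R^{C\eta}A^{C/\eta}\prod\nolimits_iE_{Cr}[f_i](z_0).
\]
\end{lemma}

\begin{proof}
Put $L=R^\eta$ and $s_j=s(C_0L)^j$ with $C_0$ large. Let $m$ be the last index with $s_m\le r/L$, or $m=0$ if there is none. Split each $f_i$ smoothly into pieces supported in $L^{-1}$-caps. At the cost of a factor $R^{C\eta}$ in $\cov_s(Y)$, we may assume that for one piece $f_i'$ of each $f_i$ we have $E_{s_j}[f_i']\asymp a_{ij}$ on $Y$ for all $j\le m$, where $a_{i0}\gtrsim L^{-2n}a_i$.

Let $P$ be the part of $Y$ in a ball of radius $Ls_j$ centered in $Y$, with $j<m$. The Loomis--Whitney inequality and \eqref{proj} give $\cov_{s_j}(P)^n\lesssim A^C\prod_i(a_{i,j+1}/a_{ij})$. We multiply these bounds over $j$. To conclude, note that $\cov_{s_m}(Y)\lesssim L^C$, and that $a_{im}\lesssim E_{Cr}[f_i](z_0)$ by \eqref{near} and Lemma~\ref{energy}(ii).
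\end{proof}

\subsection{Rescaling}
We rescale as in~\cite{BHS}. For $\xi_0\in\Omega$ and $R^{-1/2}\le\varepsilon\le1/2$ put
\[
\Lambda z=(\varepsilon\,\partial_\xi\Phi(z,\xi_0),\varepsilon^2t),\qquad\Phi'(\Lambda z,\xi')=\Phi(z,\xi_0+\varepsilon\xi')-\Phi(z,\xi_0),
\]
and $\tilde f(\xi')=\varepsilon^{n/2}f(\xi_0+\varepsilon\xi')$. Objects attached to $\Phi'$ carry a prime.

\begin{lemma}\label{rescale}
The map $\Lambda$ is a diffeomorphism with Jacobian $\asymp\varepsilon^{n+2}$, and the preimage of a ball of radius $r$ is covered by $O(1/\varepsilon)$ balls of radius $r/\varepsilon$. The function $\Phi'$ is an $\varepsilon^2R$-phase, uniformly in $\varepsilon$ and $\xi_0$. Moreover, with $\xi=\xi_0+\varepsilon\xi'$,
\begin{gather*}
|Tf(z)|=\varepsilon^{n/2}|T'\tilde f(\Lambda z)|,\qquad E_s'[\tilde f](\Lambda z)=E_{s/\varepsilon}[f](z),\\
v'(\Lambda z,\xi')=\varepsilon^{-1}\partial_x\partial_\xi\Phi(z,\xi_0)\,(v(z,\xi)-v(z,\xi_0)).
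\end{gather*}
\end{lemma}

\begin{proof}
By (P1), (P2) and Hadamard's inverse function theorem, $y=\partial_\xi\Phi(x,t,\xi_0)$ has a unique solution $x(y,t)$, whose derivatives of order $k\ge1$ are $O(R^{1-k})$. This gives the claims on $\Lambda$. By Taylor's formula, with $z'=\Lambda z$,
\[
\Phi'(z',\xi')=x'\cdot\xi'+\varepsilon^2\int_0^1(1-\sigma)\langle\partial_\xi^2\Phi(z,\xi_0+\sigma\varepsilon\xi')\xi',\xi'\rangle\,\dd\sigma .
\]
Derivatives of the last term of order $k\ge1$ in $z'$ are $O(\varepsilon^{2-2k}R^{1-k})$, which is (P1). We have $\partial_{x'}\partial_{\xi'}\Phi'=\partial_x\partial_\xi\Phi(z,\xi)\,\partial_x\partial_\xi\Phi(z,\xi_0)^{-1}$, which gives (P2). Since $V'=\varepsilon^{-2}\dd\Lambda(V)$, the matrix in (P3) is unchanged and $v'$ is as stated. The other identities are changes of variables.
\end{proof}

\section{Weighted estimates}\label{s:weighted}

The scheme of this section is that of Du and Zhang~\cite{DZ}, based on the Bourgain--Guth dichotomy~\cite{BG}. We keep the contribution of each scale separate, as this will be needed later. Corollary~\ref{refined} is a variant of refined decoupling, cf.~\cite{GIOW,ILX,CIW,Kim}.

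We use the decoupling theorem~\cite{BD}. Consider a compact hypersurface of $\R^m$ with definite second fundamental form, and boundedly overlapping pieces of it of diameter $K^{-1}$. If $\widehat F_k$ is supported within $O(K^{-2})$ of the $k$th piece, then
\begin{equation}\label{dec}
\Big\|\sum F_k\Big\|_p^2\lesssim K^\eta\sum\|F_k\|_p^2,\qquad p=\frac{2(m+1)}{m-1},\quad\eta>0 .
\end{equation}
The constant is uniform given bounds on the curvatures and on the derivatives of the surface.

\subsection{The iteration}
Let $X\subset B(0,R)$ be $1$-separated, let $\kappa>0$ be small, and let $K$ be the least power of $2$ above $R^\kappa$. Put $\varepsilon_j=K^{-j}$ and $R_j=\varepsilon_j^2R$, and fix $J$ with $R_J\ge K^{10}$. The dyadic cubes $\tau\subset\Omega$ of side $\varepsilon_j$ are said to have level $j$. Take a smooth partition of unity $(\psi_\theta)$ on $\Omega$, adapted to the doubles of the cubes $\theta$ of level $J$. Set $f_\tau=\sum_{\theta\subset\tau}\psi_\theta f$ and $u_\tau=Tf_\tau$.

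For $\tau$ of level $j\ge1$, let $\Lambda_\tau$ and $\Phi_\tau$ be given by Lemma~\ref{rescale}, with $\varepsilon=\varepsilon_j$ and $\xi_0$ the center of $\tau$. A \emph{cell} $Q$ of $\tau$ is the preimage under $\Lambda_\tau$ of a dyadic cube of side $K^3$, and $cQ$ is the preimage of the concentric dilate. Thus $|Q|\asymp K^{3n+3}\varepsilon_j^{-n-2}$. We put $w(Q)=\#(X\cap3Q)$ and consider only cells with $w(Q)>0$.

Call $n+1$ children $\tau_0,\dots,\tau_n$ of $\tau$ \emph{transversal on $Q$} if the concentric $2\varepsilon_{j+1}$-caps, once rescaled, are $K^n$-transversal for $\Phi_\tau$ at the center of $\Lambda_\tau Q$. Let $b(Q)$ be the maximum over such tuples of $\min_i\sup_Q|u_{\tau_i}|$, or $0$ if there is none. Let $p$ be either $p_1=\frac{2(n+1)}{n-1}$ or $p_2=\frac{2(n+2)}n$, and let $\frac1q=1-\frac2p$. Summing over the cubes of level $j$ and their cells, define
\[
N_j=\sum_{\tau,Q}w(Q)^{1/q}\|u_\tau\|_{L^p(Q)}^2,\qquad B_j=\sum_{\tau,Q}w(Q)^{1/q}|Q|^{2/p}b(Q)^2 .
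\]
For $p=p_2$ we set instead $B_j=0$.

\begin{lemma}\label{iter}
Suppose $1\le j\le J$, and let $\gamma=\frac{n+2}p-\frac n2$. The following hold up to terms $\Err$.
\begin{itemize}
\item[(a)] If $f$ is supported in a $K\varepsilon_j$-cap, then, with the maximum over cells of level $j$,
\[
\sum_{z\in X}\sup_{B(z,K)}|Tf|^2\lesssim K^C\max_Q(w(Q)/|Q|)^{2/p}N_j .
\]
\item[(b)] $N_j\lesssim K^C\big(N_J+\sum_{j\le i<J}B_i\big)$.
\item[(c)] $N_J\lesssim R_J^CR^\gamma\max_Qw(Q)^{1/q}\|f\|_2^2$, with the maximum over cells of level $J$, and
\[
N_J\lesssim R_J^CR^\gamma E_{CR}[f](0)^{2/p}\Big(\sum_{z\in X}E_{\sqrt R}[f](z)\Big)^{1/q}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We omit the terms $\Err$. Fix $\tau$ and $Q$, and work in rescaled coordinates. Let $z_Q$ be the center of $Q$, and let $\chi$ be a bump function equal to $1$ on $\frac32Q$ and supported in $2Q$. Since $R_j\ge K^{10}$, the nonlinear part in $z$ of $\Phi_\tau$ at $z_Q$ can be absorbed into $\chi$. So, up to a negligible error, for each child $\tau'$ the Fourier transform of $\chi\,T'\tilde f_{\tau'}$ is supported within $K^{-2}$ of the corresponding piece of the hypersurface $\xi\mapsto\partial_z\Phi_\tau(z_Q,\xi)$.

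(a) By Bernstein's inequality, $\sup_{\frac32Q}|u_\tau|^2\lesssim K^C|Q|^{-2/p}\|u_\tau\|_{L^p(2Q)}^2$. Each of the $O(1)$ cells $\tilde Q$ meeting $2Q$ has $w(\tilde Q)\ge\#(X\cap Q)$, and only $O(K^n)$ functions $f_\tau$ are nonzero. This proves (a).

(b) We first show that
\begin{equation}\label{step}
\|u_\tau\|_{L^p(Q)}^2\lesssim K^\kappa\sum_{\tau'}\|u_{\tau'}\|_{L^p(2Q)}^2+K^C|Q|^{2/p}b(Q)^2 .
\end{equation}
For $p=p_2$ this holds without the last term, by \eqref{dec} with $m=n+1$. Let $p=p_1$. Call a child significant if $\|u_{\tau'}\|_{L^p(Q)}$ is at least $K^{-n}$ times the largest of these norms. The other children are handled by the triangle inequality. Consider the vectors $v'(z_Q,\xi)\in\R^n$, where $\xi$ runs over the centers of the significant children, and let $A_0$ be a large constant.

If these vectors lie in no slab of width $A_0/K$, the simplex of largest volume which they span contains a ball of radius $\gtrsim A_0/K$. This persists when the vertices move by $O(1/K)$. So $n+1$ significant children are transversal on $Q$, and the last term of \eqref{step} dominates the left side.

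Otherwise the normals to the significant pieces are within $O(1/K)$ of a hyperplane $H$ through the origin. The points where the normal lies in $H$ project orthogonally onto a hypersurface of $H$, locally the boundary of the shadow, whose second fundamental form is uniformly definite. The Fourier supports project into $O(K^{-2})$-neighborhoods of boundedly overlapping pieces of it. Applying \eqref{dec} with $m=n$ on each translate of $H$, as in \cite{Gu2,DZ}, we obtain \eqref{step}.

Now $\Lambda_{\tau'}(3Q)$ has diameter $O(K^2)$. Hence $3Q\subset3Q'$ for every cell $Q'$ of $\tau'$ meeting $2Q$, and H\"older's inequality gives
\[
\sum_Qw(Q)^{1/q}\|u_{\tau'}\|_{L^p(2Q\cap Q')}^2\lesssim w(Q')^{1/q}\|u_{\tau'}\|_{L^p(Q')}^2 .
\]
Thus $N_j\lesssim K^\kappa N_{j+1}+K^CB_j$. Since $J\le1/\kappa$, (b) follows.

(c) Let $\varepsilon=\varepsilon_J$ and $a_Q=\varepsilon^{-n}\sup_Q|u_\theta|^2$, so that $N_J\lesssim R_J^CR^\gamma\sum_{\theta,Q}w(Q)^{1/q}a_Q$. By H\"older's inequality it is enough to show that
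\[
\sum_{\theta,Q}a_Q\lesssim R_J^CE_{CR}[f](0),\qquad\sum_{\theta,Q}w(Q)a_Q\lesssim\sum_{z\in X}E_{\sqrt R}[f](z).
\]
By Lemma~\ref{energy}(i) with $z=0$ and $s=\varepsilon R$, $a_Q$ is controlled by the integral of $|g_0[f_\theta]|^2$ over a ball of radius $C\varepsilon R$ in $B(0,CR)$. For fixed $\theta$ these balls overlap $O(R_J^{n+1})$ times. Next, \eqref{near} for $\Phi_\theta$ gives $a_Q\lesssim E_{CK^3/\varepsilon}[f_\theta](z)$ for all $z\in3Q$, and $CK^3/\varepsilon\le\sqrt R/2$. In both cases we sum over $\theta$ by Lemma~\ref{energy}(ii).
\end{proof}

\begin{corollary}\label{refined}
Let $n=2$, $\eta>0$, and $S=\sum_{z\in X}E_{\sqrt R}[f](z)$. If $\kappa$ is small enough,
\begin{equation}\label{L4}
\sum_{z\in X}\sup_{B(z,R^\kappa)}|Tf|^2\lesssim R^\eta E_{CR}[f](0)^{1/2}S^{1/2}+\Err .
\end{equation}
If $V(z,\xi)$ is within $O(R^{-1/2})$ of a fixed plane through the origin for all $|z|<2R$ and $\xi\in\supp f$, then
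\begin{equation}\label{L6}
\sum_{z\in X}\sup_{B(z,R^\kappa)}|Tf|^2\lesssim R^{\eta-1/3}E_{CR}[f](0)^{1/3}S^{2/3}+\Err .
\end{equation}
\end{corollary}

\begin{proof}
Use Lemma~\ref{iter} with $j=1$ and $J$ maximal, so that $R_J<K^{12}$. The choice $p=4$ gives \eqref{L4}. For \eqref{L6} take $p=6$. By Lemma~\ref{rescale}, at every level the vectors $v'$ coming from $\supp f$ are within $O(K^{-5})$ of a line. So no three children with $f_{\tau_i}\ne0$ are transversal, and all $B_i$ vanish.
\end{proof}

\subsection{The Du--Zhang inequality}
We call a $1$-separated set $X\subset B(0,R)$ \emph{$n$-dimensional} if every ball of radius $r\ge1$ contains $O(r^n)$ of its points. Graphs are $n$-dimensional.

\begin{proposition}\label{DZ}
Let $X$ be $n$-dimensional and let $f$ be supported in an $\varepsilon$-cap, where $R^{-1/4}\le\varepsilon\le1$. For every $\eta>0$,
\[
\sum_{z\in X}|Tf(z)|^2\lesssim\varepsilon^{\frac{n-1}{n+1}}R^{\frac n{n+1}+\eta}\|f\|_2^2 .
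\]
\end{proposition}

\begin{proof}
Take $p=p_1$, so that $\frac1q=\frac2{n+1}$ and $\gamma=-\frac1{n+1}$, and take $J$ maximal. By Lemma~\ref{rescale}, $w(Q)\lesssim K^C\varepsilon_j^{-n-1}$ at level $j$. If we start from a level with $\varepsilon/K\le\varepsilon_j\le\varepsilon$, the factor in Lemma~\ref{iter}(a) is $O(K^C\varepsilon^{\frac{n-1}{n+1}})$. By (c), $N_J\lesssim K^CR^{\frac n{n+1}}\|f\|_2^2$. As $\kappa$ is arbitrarily small, it remains to prove that for $1\le j<J$
\begin{equation}\label{broad}
B_j\lesssim R^{\frac n{n+1}+C\sqrt\kappa}\|f\|_2^2 .
\end{equation}

Fix $\tau$ of level $j$ and one of the $K^C$ tuples of children $\tau_0,\dots,\tau_n$. Let $Z$ be the set of centers $z_Q$ of the cubes $\Lambda_\tau Q$ for which this tuple is transversal on $Q$. The numbers $\omega_Q=\varepsilon_j^{n+1}w(Q)$ satisfy, by Lemma~\ref{rescale},
\begin{equation}\label{frost}
\sum\nolimits_{z_Q\in B(z,r)}\omega_Q\lesssim K^Cr^n,\qquad r\ge1 .
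\end{equation}
The contribution of the tuple to $B_j$ is at most
\[
K^C(R/R_j)^{\frac n{n+1}}\sum_{z_Q\in Z}\omega_Q^{\frac2{n+1}}\min_i\sup_{\Lambda_\tau Q}|T'\tilde f_{\tau_i}|^2 .
\]
Cover $Z$ by balls $D$ of radius $R_j/4$, with $R_j/4$-separated centers $z_D\in Z$. Define $f_i^D$ by truncating $g'_{z_D}[\tilde f_{\tau_i}]$ to $B(0,CR_j)$, returning to the variable $\xi$, and multiplying by a bump function which equals $1$ on the cap of $\tau_i$ and is supported in its double. By \eqref{near}, $T'(\tilde f_{\tau_i}-f_i^D)$ is negligible on $2D$. Moreover
\[
\sum_D\|f_i^D\|_2^2\lesssim\sum_DE_{C\varepsilon_jR}[f_{\tau_i}](\Lambda_\tau^{-1}z_D)\lesssim\|f_{\tau_i}\|_2^2 ,
\]
because the balls given by Lemma~\ref{energy}(i) with $z=0$ have bounded overlap.

We may therefore fix $D$, replace $\tilde f_{\tau_i}$ by $f_i^D$, and normalize $\max_i\|f_i^D\|_2=1$. Let $Y$ be the set of $z_Q\in Z\cap D$ with $\omega_Q\asymp\omega$ and $\min_i\sup_{\Lambda_\tau Q}|T'f_i^D|^2\asymp a$. The values $a\le R_j^{-n-1}$ are harmless, and $O(\log^2R)$ dyadic pairs $(\omega,a)$ remain. By \eqref{near} and Lemma~\ref{multi} for $\Phi_\tau$, with $\eta=\sqrt\kappa$, $A=K^n$ and $s=K^4R_j^{2\eta}$, we have $(\#Y)^na^{n+1}\lesssim R^{C\sqrt\kappa}$. By \eqref{frost}, $\#Y\lesssim K^CR_j^n/\omega$. Hence
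\begin{equation}\label{level}
\omega^{\frac2{n+1}}a\,\#Y\lesssim R^{C\sqrt\kappa}(\omega^2\#Y)^{\frac1{n+1}}\lesssim R^{C\sqrt\kappa}(\omega R_j^n)^{\frac1{n+1}} .
\end{equation}
Since $\omega\lesssim K^C$, this proves \eqref{broad}.
\end{proof}

\section{An improved trilinear estimate}\label{s:tri}

In this section $n=2$. Our aim is the following.

\begin{proposition}\label{tri}
There is $c>0$ with the following property for large $R$. Let $X\subset B(0,R)$ be $1$-separated, with at most $R^cr^2$ points in each ball of radius $r\ge1$. Let $f_0,f_1,f_2$ be $R^c$-transversal at each point of $X$, with $\|f_i\|_2\le1$. If $\sup_{B(z,R^c)}|Tf_i|^2\ge a$ for all $i$ and all $z\in X$, then $a\,\#X\le R^{2/3-c}$.
\end{proposition}

\subsection{Projections}
A \emph{strip} $S$ of width $\rho_S$ is the set of unit vectors within $\rho_S$ of a plane $H_S\subset\R^3$ through the origin. He's theorem \cite[Theorem 1]{He}, for projections of $\R^3$ onto planes, is the following. Given $d\in(0,3)$ and $\nu>0$, there is $\epsilon>0$ such that the next statement holds for small $\delta$. Let $P\subset B(0,1)$ satisfy $\cov_\delta(P)\ge\delta^{-d+\epsilon}$ and
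\begin{equation}\label{nonconc}
\cov_\delta(P\cap B(x,\rho))\le\delta^{-\epsilon}\rho^\nu\cov_\delta(P)\qquad\text{for all }x\text{ and }\rho\ge\delta .
\end{equation}
Let $\mu$ be a probability measure on the sphere with $\mu(S)\le\delta^{-\epsilon}\rho_S^\nu$ whenever $\rho_S\ge\delta$. Then, for $V$ outside a set of $\mu$-measure at most $\delta^\epsilon$, one has $\cov_\delta(\pi_VP')\ge\delta^{-2d/3-\epsilon}$ for all $P'\subset P$ with $\cov_\delta(P')\ge\delta^\epsilon\cov_\delta(P)$.

We say that a direction $V$ is \emph{exceptional} for $P$ if some $P'\subset P$ has
\[
\cov_\delta(P')\ge\delta^{\epsilon_0}\cov_\delta(P),\qquad\cov_\delta(\pi_VP')<\delta^{-\epsilon_0}\cov_\delta(P)^{2/3},
\]
where $\epsilon_0$ is the constant of the next lemma.

\begin{lemma}\label{cover}
There is $\epsilon_0>0$ such that the following holds for small $\delta$. Suppose that $P\subset B(0,1)$, that $\delta^{-1/3}\le\cov_\delta(P)\le\delta^{-8/3}$, and that \eqref{nonconc} holds with $\epsilon=\epsilon_0$ and $\nu=\frac1{18}$. Then any set $\mathcal E$ of at most $\delta^{-3}$ exceptional directions is covered by strips with $\rho_S\ge\delta$ and $\sum\rho_S^{1/18}\le\delta^{\epsilon_0/2}$.
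\end{lemma}

\begin{proof}
Cover $[\frac13,\frac83]$ by finitely many intervals $|d'-d|<\epsilon(d)/2$, and let $\epsilon_0$ be the least of the numbers $\epsilon(d)/2$. By He's theorem, a measure on $\mathcal E$ with $\mu(S)\le\rho_S^{1/18}$ for all $\rho_S\ge\delta$ has mass less than $\delta^{\epsilon_0}$. As $\mathcal E$ is finite, only finitely many of these constraints matter. Linear programming duality gives weights $w_S\ge0$ with $\sum w_S\mathbf 1_S\ge1$ on $\mathcal E$ and $\sum w_S\rho_S^{1/18}\le\delta^{\epsilon_0}$. Select each $S$ independently with probability $\min(1,10w_S\log\frac1\delta)$. A given point of $\mathcal E$ is missed with probability at most $\delta^{10}$, so by Markov's inequality some selection has both required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{tri}}
Suppose that there is a sequence of counterexamples with $c\to0$ and $R\to\infty$. Write $u^*(z)=\sup_{B(z,R^c)}|u|$. By \eqref{near} and Lemma~\ref{multi}, $(\#X)^2a^3\le R^{o(1)}$. Since $\#X\le R^{2+o(1)}$ and $a\,\#X\ge R^{2/3-o(1)}$, we get
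\[
\#X=R^{2+o(1)},\qquad a=R^{-4/3+o(1)} .
\]

\emph{Step 1: regularization.} As in~\cite{KS}, we pass to a subsequence and to subsets of $X$ of relative size $R^{-o(1)}$, so that the following holds with nondecreasing functions $b$ and $e_i$. Every dyadic cube of side $\asymp R^\alpha$ meeting $X$ contains $R^{b(\alpha)+o(1)}$ points of $X$. At the continuity points $\alpha\in(0,1)$ of $e_i$,
\[
E_{R^{\alpha+o(1)}}[f_i](z)=R^{e_i(\alpha)+o(1)}\qquad\text{uniformly in }z\in X .
\]
To achieve this, pigeonhole first the energies and then, from the smallest scale up, the numbers of points in cubes, for $\alpha$ in a grid whose mesh tends to zero slowly. Then use Helly's selection theorem.

The function $b$ is $3$-Lipschitz, with $b(0)=0$, $b(1)=2$ and $b(\alpha)\le2\alpha$. Also $-\frac43\le e_i\le0$. Lemma~\ref{multi}, applied to the part of $X$ in a cube, shows that
\[
G=e_0+e_1+e_2-2b
\]
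is nondecreasing on $(0,1)$. But $G(0^+)\ge-4\ge G(1^-)$. So $G=-4$, the functions $e_i$ are continuous, and $e_i(1):=e_i(1^-)=0$.

\emph{Step 2: the profiles at $\alpha=2^{-j}$.} We claim that
\begin{equation}\label{rigid}
b(\alpha)=2\alpha,\qquad e_i(\alpha)=\tfrac43(\alpha-1),\qquad\alpha=1,\tfrac12,\tfrac14,\dots
\end{equation}
This holds for $\alpha=1$. Assume it for $\alpha$, and apply \eqref{L4} at scale $\asymp R^\alpha$ to the part of $X$ in a cube, with origin at a point of that part (or to all of $X$, if $\alpha=1$). We obtain
\[
b(\alpha)-\tfrac43\le\tfrac12e_i(\alpha)+\tfrac12\big(b(\alpha)+e_i(\alpha/2)\big),
\]
that is, $e_i(\alpha/2)\ge\frac43(\frac\alpha2-1)$. On the other hand $\sum_ie_i(\alpha/2)=2b(\alpha/2)-4\le2\alpha-4$. So equality holds throughout, which proves the claim.

\emph{Step 3: strips contribute little.} Let $\alpha=2^{-j}\le\frac12$, $r=R^\alpha$ and $\rho=r^{-1/2}$. Let $m$ satisfy $|\partial^\beta m|\lesssim\rho^{-|\beta|}$, and suppose that $\dist(V(z_0,\xi),H)\lesssim\rho$ on $\supp m$, for some point $z_0$ and some plane $H$ through the origin. Let $D$ be a dyadic cube of side $\asymp r$ which meets $X$ and is within $O(R^{1/2})$ of $z_0$. Near $D$ we have $V(z,\xi)=V(z_0,\xi)+O(R^{-1/2})$, so \eqref{L6} applies to $mf_i$ at scale $\asymp r$. By Lemma~\ref{energy}(ii), \eqref{rigid} and the continuity of $e_i$,
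\[
\sum_{z\in X\cap D}(T(mf_i))^*(z)^2\le R^{o(1)}r^{-1/3}(ar^{4/3})^{1/3}(r^2ar^{2/3})^{2/3}=R^{o(1)}r^{2-1/9}a .
\]
Therefore, uniformly in $m$ and $D$,
\begin{equation}\label{strip}
\frac1{\#(X\cap D)}\sum_{z\in X\cap D}(T(mf_i))^*(z)\le R^{o(1)}\rho^{1/9}\sqrt a .
\end{equation}

\emph{Step 4: choice of scales.} Fix an integer $l_0>23/\epsilon_0$ and a power of two $k\le4^{-l_0}/10$. Put $L=R^k$ and $\delta=1/L$. For each $l=1,\dots,l_0$ we find an interval $I_l=[\alpha_l-k,\alpha_l]\subset[4^{-l}-k,2\cdot4^{-l}]$ such that
\begin{equation}\label{block}
b(\alpha_l)-b(\alpha_l-x)\ge x/2\quad(0\le x\le k),\qquad b(\alpha_l)-b(\alpha_l-k)\le5k/2 .
\end{equation}
The function $b(\alpha)-2\alpha$ is nonpositive and vanishes at the ends of $[4^{-l},2\cdot4^{-l}]$. So its minimum over the multiples of $k/2$ in this interval is attained at an interior point $\alpha^*$, and
\[
b(\alpha^*)-b(\alpha^*-k/2)\le k\le b(\alpha^*+k/2)-b(\alpha^*).
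\]
Let $\alpha_l$ maximize $b(\alpha)-\alpha$ on $[\alpha^*,\alpha^*+k/2]$. Then $b(\alpha_l)-b(\alpha_l-x)$ is at least $x$ if $x\le\alpha_l-\alpha^*$, and at least $k/2$ otherwise. Since $I_l\supset[\alpha^*-k/2,\alpha^*]$ and $b$ is $3$-Lipschitz, \eqref{block} follows. The intervals $I_l$ are disjoint and lie in $(2k,\frac12]$.

Let $D$ be a dyadic cube of side $\asymp R^{\alpha_l}$ meeting $X$, with center $z_D$, and let $P_D$ be $X\cap D$ rescaled into the unit ball. By \eqref{block}, Lemma~\ref{cover} applies to $P_D$. Take a smooth partition of unity $(\psi_\theta)$ on $\Omega$, subordinate to $O(L^2)$ caps $\theta$ of size $1/L$ with centers $\xi_\theta$. Call $\theta$ \emph{bad at} $z\in X$ if, for some $l$, the direction $V(z_D,\xi_\theta)$ is exceptional for $P_D$, where $D$ is the cube of side $\asymp R^{\alpha_l}$ containing $z$.

\emph{Step 5: removing the bad caps.} Let $D_0$ be a dyadic cube of side $\asymp L^2$ meeting $X$, with center $z_0$. The bad caps are the same at all points of $X\cap D_0$. Cover their directions by Lemma~\ref{cover}, and increase each width $\rho$ to the next number of the form $R^{-2^{-j}}$, which is at most $\sqrt\rho$. The new widths $\rho_S\ge1/L$ take boundedly many values, and
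\[
\sum\nolimits_S\rho_S^{1/9}\le l_0L^{-\epsilon_0/2}.
\]
Every bad cap lies in one of the sets $\Omega_S=\{\xi:\dist(V(z_0,\xi),H_S)\le C\rho_S\}$.

For each width $\rho$ take a smooth partition of unity on $2\Omega$ at scale $\rho$. Assign each piece whose support meets some $\Omega_S$ with $\rho_S=\rho$ to one such $S$. Let $\chi_S$ be the sum of the pieces assigned to $S$, and put
\[
\chi_\rho=\sum_{\rho_S=\rho}\chi_S,\qquad m_S=\chi_S\prod_{\rho>\rho_S}(1-\chi_\rho),\qquad m_*=\prod_\rho(1-\chi_\rho).
\]
Then $m_*+\sum m_S=1$, and $m_*\psi_\theta=0$ for bad $\theta$. Step 3 applies to each $m_S$, on the subcubes of $D_0$ of side $\asymp\rho_S^{-2}$. So the mean of $\sum_{i,S}(T(m_Sf_i))^*$ over $X\cap D_0$ is $o(\sqrt a)$. Hence, at half of the points of $X\cap D_0$, we have $(T(m_*f_i))^*\ge\sqrt a/2$ for all $i$.

At such a point $z$ there is, for each $i$, a cap $\theta_i$ which is not bad and satisfies $(T(m_*\psi_{\theta_i}f_i))^*(z)\gtrsim L^{-2}\sqrt a$. By \eqref{near} and Lemma~\ref{energy}(ii),
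\begin{equation}\label{good}
E_{L^2}[\psi_{\theta_i}f_i](z)\gtrsim L^{-4}a .
\end{equation}
Letting $D_0$ vary and pigeonholing, we find caps $\theta_0,\theta_1,\theta_2$ and $X'\subset X$ with $\#X'\gtrsim L^{-6}\#X$, such that at every $z\in X'$ no $\theta_i$ is bad and \eqref{good} holds.

\emph{Step 6: conclusion.} Regularize $X'$ and the functions $\psi_{\theta_i}f_i$ as in Step 1, the energies being considered for $\alpha>2k$. Denote the resulting functions by $b'$, $e_i'$ and $G'$. Since $X'\subset X$, the function $b-b'$ is nondecreasing, and its total increase is at most $6k$. So it increases by $\epsilon_0k/2$ or more on at most $12/\epsilon_0$ of the intervals $I_l$.

Let $I_l$ be any other interval, let $\beta$ be the increase of $b$ on it, and let $D$ be a cube of side $\asymp R^{\alpha_l}$ meeting $X'$. The subset $P'\subset P_D$ corresponding to $X'\cap D$ has $\cov_\delta(P')\ge\delta^{\epsilon_0}\cov_\delta(P_D)$. As $\theta_i$ is not bad, the projection of $P'$ along $V(z_D,\xi_{\theta_i})$ has $\delta$-covering number at least $R^{\epsilon_0k+2\beta/3-o(1)}$. Replacing $z_D$ by a point of $X'\cap D$ changes this direction by less than $\delta$, so \eqref{proj} yields
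\[
e_i'(\alpha_l^+)-e_i'((\alpha_l-k)^-)\ge\epsilon_0k+2\beta/3 .
\]
Thus $G'$ increases by at least $3\epsilon_0k$ across $I_l$.

By Lemma~\ref{multi}, $G'$ is nondecreasing on $(2k,1)$. By \eqref{good} and $b'(2k)\le4k$ we have $G'((2k)^+)\ge-4-20k$, while $G'(1^-)\le-2b'(1)\le-4+12k$. So there are at most $11/\epsilon_0$ intervals of the second kind. This contradicts $l_0>23/\epsilon_0$. \qed

\begin{corollary}\label{light}
For every $\beta\in(0,1)$ there is $\beta'\in(0,\beta)$ such that the following holds. If $X$ is $2$-dimensional, $\|f\|_2\lesssim1$ and $\sum_{z\in X}E_{\sqrt R}[f](z)\lesssim R^{3/2-\beta}$, then $\sum_{z\in X}|Tf(z)|^2\lesssim R^{2/3-\beta'}$.
\end{corollary}

\begin{proof}
Let $c$ be given by Proposition~\ref{tri} for the phases $\Phi_\tau$. We claim that \eqref{broad} improves to $B_j\lesssim R^{2/3+C\sqrt\kappa}R_j^{-c/6}$. This follows from \eqref{broad} if $R_j^{c/4}\le K^C$, so assume the contrary. If $\omega\le R_j^{-c/2}$, the gain is already in \eqref{level}. If $\omega>R_j^{-c/2}$, then by \eqref{frost} Proposition~\ref{tri} applies to $Y$ and the $f_i^D$, at scale $R_j/4$. It gives $a\,\#Y\le R_j^{2/3-c}$, and the claim follows.

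Now use Lemma~\ref{iter} with $p=6$, $j=1$ and $R^\nu\le R_J<K^2R^\nu$, where $\nu>10\kappa$. We get
\[
\sum_{z\in X}|Tf(z)|^2\lesssim R^{2/3+C\sqrt\kappa}\big(R^{C\nu-2\beta/3}+R^{-c\nu/6}\big).
\]
Choose first $\nu$ and then $\kappa$ small.
\end{proof}

\section{The hyperbolic plane}\label{s:hyp}

In this section $\varphi$ and $T$ are those of Section~\ref{s:cauchy} for the Klein disc. A \emph{ray} is a curve \eqref{ray} with $|y|\le10t_0$ and $\frac1{40}\le|\xi|\le\frac12$. The distance between two rays is that between their parameters $(y,\xi)$. The \emph{track} of a ray is the complete geodesic on which it travels. Tracks are chords of the disc, and we compare them in the Euclidean Hausdorff distance.

\subsection{A forbidden configuration}
The next lemma is false in $\R^2\times\R$, where all the rays can be taken in one tilted plane. It is the only place where the curvature is used for the upper bound.

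\begin{lemma}\label{forbidden}
There are $N_0,A\ge2$ such that, for small $\sigma>0$, there is no configuration of a point $z=(x,t)$ with $|z|\le t_0$ and rays $\ell_1,\dots,\ell_5$, $\ell_1',\dots,\ell_{N_0}'$ with the following properties:
\begin{itemize}
\item[(i)] the rays $\ell_j'$ are $\sigma$-separated, and the tracks of the $\ell_k$ are $\sigma$-separated and at distance at least $\sigma$ from $x$;
\item[(ii)] each $\ell_j'$ passes within $\sigma^A$ of $z$ and of each $\ell_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\ell_1,\dots,\ell_5$ have distinct tracks which avoid $x$. We first show that only finitely many rays pass through $z$ and meet all of them.

Let $d_k>0$ be the hyperbolic distance from $x$ to the $k$th track, and let $\theta_k$ be the direction of the perpendicular. Suppose that the geodesic through $x$ with direction $\theta$ meets this track at signed distance $r_k$ from $x$, and $s_k$ from the foot of the perpendicular. With $\phi=\theta-\theta_k$, hyperbolic trigonometry gives
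\[
r_k(\theta)=\frac12\log\frac{\cos\phi+\tanh d_k}{\cos\phi-\tanh d_k},\qquad s_k(\theta)=\frac12\log\frac{\cos\phi+\sinh d_k\sin\phi}{\cos\phi-\sinh d_k\sin\phi}.
\]
The ray $\ell_k$ reaches that point at time $t+\alpha_k+\beta_ks_k$, for constants $\alpha_k$ and $\beta_k\ne0$. So a ray through $z$ with direction $\theta$ which meets $\ell_k$ has inverse speed $(\alpha_k+\beta_ks_k)/r_k$, and it is determined by $\theta$. If infinitely many rays met all the $\ell_k$, they would accumulate at another such ray. By analyticity we would have
\begin{equation}\label{identity}
(\alpha_1+\beta_1s_1)\,r_k=(\alpha_k+\beta_ks_k)\,r_1
\end{equation}
on an interval, for each $k$.

Both $r_k$ and $s_k$ continue to multivalued functions on $\mathbb C$, with logarithmic singularities exactly on $Z_k=\{\theta_k\pm\arccos\tanh d_k\}+\pi\mathbb Z$. Continue \eqref{identity} along a loop with arbitrary winding numbers $\nu=(\nu_j)$ around the points of $Z_1\cup Z_k$ in $[\theta_1-\pi,\theta_1+\pi)$, and winding number zero around the others. This adds $i\pi\mathsf R_k(\nu)$ to $r_k$ and $i\pi\mathsf S_k(\nu)$ to $s_k$, where $\mathsf R_k$ and $\mathsf S_k$ are linear forms with coefficients $\pm1$ on $Z_k$ and $0$ elsewhere. We obtain a polynomial identity in $\nu$, whose quadratic part is
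\[
\beta_1\mathsf S_1\mathsf R_k=\beta_k\mathsf S_k\mathsf R_1 .
\]
At the two points $\theta_1\pm\arccos\tanh d_1$, the coefficients of $\mathsf R_1$ are equal and those of $\mathsf S_1$ are opposite. So $\mathsf R_1$ does not divide $\mathsf S_1$. Hence it divides $\mathsf R_k$, and $Z_k=Z_1$. Now $Z_k$ consists of the directions of the two ideal endpoints of the $k$th track and their opposites. Only four geodesics avoiding $x$ give the same set, which is a contradiction.

To make this quantitative we use that the structure $\R_{\mathrm{an}}$ of globally subanalytic sets is o-minimal and polynomially bounded~\cite{DM}. All the conditions above are definable in it, since the rays depend analytically on parameters in a compact semialgebraic set. A definable family of finite sets has bounded cardinality. So the number of rays just considered is always less than some $N_0\geq2$. On the compact set of configurations satisfying (i), let $F(\sigma)$ be the minimum of the largest distance occurring in (ii). Then $F$ is definable and positive. By polynomial boundedness, $F(\sigma)>\sigma^A$ for some $A\ge2$ and all small $\sigma$.
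\end{proof}

\subsection{The estimate on graphs}

\begin{proposition}\label{hyp}
There is $c_0>0$ such that $\sum_{z\in X}|Tf(z)|^2\lesssim R^{2/3-2c_0}\|f\|_2^2$ for all graphs $X$ and all $f\in L^2(\mathcal A)$.
\end{proposition}

\begin{proof}
Assume $\|f\|_2=1$. For $\beta>0$, and $\beta'$ as in Corollary~\ref{light}, put
\[
\delta=R^{-1/2+\beta},\qquad\rho=R^{-2\beta},\qquad\vartheta=R^{-\beta'/4}\ge\rho,\qquad\sigma=\rho^{3N_0+15}.
\]
Fix $\beta$ so small that $\sigma^A\ge R^{-1/4}$. Then $\delta=o(\sigma^A)$.

\emph{Wave packets.} Split $f$ smoothly into caps of size $\asymp R^{-1/2}$ and expand each piece in a Fourier series. This gives $f=\sum_\Gamma f_\Gamma$. Here $f_\Gamma$ is a multiple of $\e^{-iy\cdot\xi/h}$ times a bump function adapted to a cap with center $\xi_\Gamma$, and $y$ runs over a lattice of spacing $\asymp R^{-1/2}$. For any family $\mathbb W$ of packets, $f_{\mathbb W}=\sum_{\Gamma\in\mathbb W}f_\Gamma$ satisfies $\|f_{\mathbb W}\|_2^2\lesssim\sum_{\mathbb W}\|f_\Gamma\|_2^2\lesssim1$. We identify $\Gamma$ with the tube
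\[
\{z\in B(0,t_0):|\partial_\xi\varphi(z,\xi_\Gamma)-y|\le\delta\},
\]
which is empty or lies within $O(\delta)$ of the ray $\ell_{y,\xi_\Gamma}$. When discussing incidences we identify $z\in X$ with $hz$.

Since $\Phi(0,\xi)=0$, Lemma~\ref{energy}(i) shows that the packets with $z\notin\Gamma$ contribute negligibly to $Tf_{\mathbb W}(z)$ and to $E_{\sqrt R}[f_{\mathbb W}](z)$. In particular the latter is $\lesssim\sum_{\Gamma\in\mathbb W,\,\Gamma\ni z}\|f_\Gamma\|_2^2+\Err$. Let $\mu$ be $R^{-2}$ times the counting measure on $X$. By Corollary~\ref{light}, for $X'\subset X$,
\begin{equation}\label{lighttubes}
\mu(X'\cap\Gamma)\le\rho\delta\ \text{ for all }\Gamma\in\mathbb W\quad\Longrightarrow\quad\sum_{z\in X'}|Tf_{\mathbb W}(z)|^2\lesssim R^{2/3-\beta'}.
\end{equation}
Since $X$ is a graph, $\mu(U\times\R)\lesssim|U|$ for every rectangle $U$ with sides at least $\delta$.

\emph{Covering $X$ by tubes.} Choose tubes $\Gamma_1,\Gamma_2,\dots$ successively, as long as it is possible to make $X_k=X\cap\Gamma_k\setminus\bigcup_{j<k}\Gamma_j$ satisfy $\mu(X_k)>\rho\delta$. The process stops after at most $M_0=\lceil C/(\rho\delta)\rceil$ steps. By \eqref{lighttubes}, the points left over contribute $O(R^{2/3-\beta'})$. By the graph property,
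\begin{equation}\label{tracks}
\#\{k:\text{the track of }\Gamma_k\text{ is within }r\text{ of a given chord}\}\lesssim rM_0,\qquad r\ge\delta .
\end{equation}
Call $\Gamma$ \emph{heavy} if $\sum\mu(\Gamma\cap X_k)>\rho\delta$, where the sum is over those $k$ with $|\xi_{\Gamma_k}-\xi_\Gamma|\ge\vartheta$.

\emph{Packets which are not heavy.} Divide the frequency plane into squares $\omega$ of side $\vartheta$, and let $X_\omega$ be the union of the $X_k$ with $\xi_{\Gamma_k}\in\omega$. On $X_\omega$ we estimate the non-heavy packets with $\xi_\Gamma\notin3\omega$ by \eqref{lighttubes}, and those with $\xi_\Gamma\in3\omega$ by Proposition~\ref{DZ}. Summing over $\omega$ we get a total of
\begin{equation}\label{nonheavy}
O\big(\vartheta^{-2}R^{2/3-\beta'}+\vartheta^{1/3}R^{2/3+\eta}\big)=O\big(R^{2/3-\beta'/12+\eta}\big).
\end{equation}

\emph{Heavy packets.} We claim that no point $z=(x,t)$ lies in $N=\lceil\rho^{-4}\rceil$ heavy tubes with $\sigma$-separated rays.

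Let $\Gamma\ni z$ be heavy. If $c_1$ is a small constant, $\mu(\Gamma\cap B(z,c_1\rho))\le\rho\delta/2$. Along the ray of $\Gamma$, the time derivative of $\partial_\xi\varphi(\,\cdot\,,\xi_{\Gamma_k})$ differs from $2(\xi_\Gamma-\xi_{\Gamma_k})$ by at most $|\xi_\Gamma-\xi_{\Gamma_k}|$, because $B_0$ and $t_0$ are small. So if $|\xi_{\Gamma_k}-\xi_\Gamma|\ge\vartheta$, then $\Gamma\cap\Gamma_k$ has length $O(\delta/\vartheta)$, and $\mu(\Gamma\cap\Gamma_k)\lesssim\delta^2/\vartheta$. Therefore $\Gamma$ meets $\gtrsim\rho\vartheta/\delta\gtrsim\rho^3M_0$ tubes $\Gamma_k$ outside $B(z,c_1\rho)$.

Suppose that the track of such a $\Gamma_k$ passes within $\sigma$ of $x$. As rays have speed $\asymp1$, it then passes within $O(\sigma)$ of two points of the track of $\Gamma$ which are $\gtrsim\rho$ apart. So the two tracks are within $O(\sigma/\rho)$. By \eqref{tracks} this happens for $o(\rho^3M_0)$ indices. Thus $\Gamma$ meets $\Gamma_k$ for all $k$ in a set $\mathcal K(\Gamma)\subset\{1,\dots,M_0\}$ of density $\gtrsim\rho^3$, and the corresponding tracks are at distance at least $\sigma$ from $x$.

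If the claim fails, an index $k\le M_0$ belongs on average to $\gtrsim\rho^3N\ge\rho^{-1}$ of the $N$ sets $\mathcal K(\Gamma)$. Count pairs consisting of an index and $N_0$ sets containing it. By convexity, as in the K\H{o}v\'ari--S\'os--Tur\'an argument, some $N_0$ of the sets have $\gtrsim\rho^{3N_0}M_0$ common elements. Since $\sigma=o(\rho^{3N_0})$, \eqref{tracks} lets us choose five of these with $\sigma$-separated tracks. As $\delta=o(\sigma^A)$, this contradicts Lemma~\ref{forbidden}, and the claim is proved.

Now divide the frequency plane into squares $\omega$ of side $\sigma$, and let $f_\omega$ be the sum of the heavy packets with $\xi_\Gamma\in\omega$. By the claim, the heavy tubes through a given point come from $O(\rho^{-4})$ squares. By the Cauchy--Schwarz inequality and Proposition~\ref{DZ},
\[
\sum_{z\in X}\Big|\sum_\omega Tf_\omega(z)\Big|^2\lesssim\rho^{-4}\sum_\omega\sum_{z\in X}|Tf_\omega(z)|^2+\Err\lesssim\rho^{-4}\sigma^{1/3}R^{2/3+\eta}\le\rho R^{2/3+\eta}.
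\]
With \eqref{nonheavy} and $\eta=\beta'/24$, this proves the proposition for $c_0=\beta'/48$.
\end{proof}

\section{Pointwise convergence}\label{s:pc}

We can now state and prove the full version of our result. Together with Lemma~\ref{smoothing} it implies Theorem~\ref{intro}.

\begin{theorem}\label{main}
Let $M$ be a complete Riemannian manifold of dimension $n\ge2$.
\begin{enumerate}
\item Always $s_c(M)\le1-\frac1{2(n+1)}$.
\item If $M$ has the local smoothing property, then $s_c(M)\le\frac n{2(n+1)}$.
\item If moreover $M$ is a surface of curvature $-1$, then $s_c(M)\le\frac13-c_0$, where $c_0>0$ is an absolute constant.
\item $s_c(\HH^2)\ge\frac4{15}$.
\end{enumerate}
\end{theorem}

The bound in (2) is attained by $\R^n$. For compact manifolds, (1) improves on the exponents $9/10$ for $n=3$ and $1$ for $n\ge4$ in~\cite{WZ}.

\begin{proof}[Proof of (1)--(3)]
Let $s$ exceed the stated bound. Write $f\in H^s$ as $f_0+\sum_{k\ge k_0}f_k$, where $f_0$ has bounded spectrum and $f_k$ has frequency $2^k$. Each $\e^{-it\Delta}f_k$ is continuous in $(x,t)$. We apply Proposition~\ref{reduction}, using Proposition~\ref{DZ} for (1) and (2) and Proposition~\ref{hyp} for (3). Every point then has a neighborhood $U$ with
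\[
\sum_k\Big\|\sup_{0\le t\le1}|\e^{-it\Delta}f_k|\Big\|_{L^2(U)}<\infty .
\]
So for a.e.\ $x$ the series $\sum_k\e^{-it\Delta}f_k(x)$ converges uniformly in $t\in[0,1]$. Its sum represents the solution, is continuous in $t$, and equals $f(x)$ at $t=0$.
\end{proof}

\begin{proof}[Proof of (4)]
We adapt the examples of \cite{B16,LR} to Fermi coordinates, in which
\[
g=\dd r^2+\cosh^2r\,\dd y^2,\qquad-\Delta=\partial_r^2+\tanh r\,\partial_r+(\cosh r)^{-2}\partial_y^2 .
\]
For a large power of two $\lambda$, put
\[
b=\lambda^{-3/5},\quad N=\lfloor\lambda^{2/15}/10\rfloor,\quad D=\frac\lambda N,\quad\xi_k=D\Big(k+\frac1{2N}\Big),\quad\tau(t)=\frac{\tanh2\lambda t}{2\lambda}.
\]
Let $t_j\in(0,b^2]$ be the times with $\tau(t_j)=2\pi j/D^2$, $j\in\mathbb N$. As $\lambda$ varies, these times form a sequence tending to $0$. Let $\mathcal Mf$ be the supremum of $|\e^{-it\Delta}f|$ along it.

Suppose $s_c(\HH^2)<s<1$, and let $B$ be a large ball. Then $\mathcal Mf$ is finite a.e.\ for all $f\in H^s$, so $\mathcal M$ is continuous in measure on $B$ by Banach's principle. By Nikishin's theorem~\cite{Ni}, such a sublinear operator on a Hilbert space is bounded into $L^{2,\infty}(E)$ for some $E\subset B$ of positive measure. By averaging over isometries, every measurable $F\subset B$ has an isometric image meeting $E$ in measure $\gtrsim|F|$. Since $\mathcal M$ commutes with isometries,
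\begin{equation}\label{weak}
\|\mathcal Mf\|_{L^{2,\infty}(B)}\lesssim\|f\|_{H^s}.
\end{equation}

Take $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and for $0\le t\le b^2$ let
\[
W(r,y,t)=(bN)^{-1/2}\chi\Big(\frac{r-2\lambda t}b\Big)\chi(y)\,\e^{i(\lambda r-\lambda^2t)}\sum_{k=1}^N\e^{i(\xi_ky-\xi_k^2\tau(t))}.
\]
On the support of $W$ we have $|r|\lesssim\lambda b^2$, and so $|(\cosh r)^{-2}-\tau'(t)|\lesssim\lambda b^3$. The summands are almost orthogonal in $y$. Hence $\|W(0)\|_2\lesssim1$, and $F=(i\partial_t-\Delta)W$ satisfies
\[
\|F(t)\|_2\lesssim b^{-2}+\lambda+\lambda^3b^3\lesssim b^{-2}.
\]
The $H^1$ norms obey the same bounds multiplied by $\lambda$. By interpolation, $\|W(0)\|_{H^s}\lesssim\lambda^s$ and $\|F(t)\|_{H^s}\lesssim\lambda^sb^{-2}$. Duhamel's formula gives
\[
\max_j|W(t_j)|\le\mathcal MW(0)+\int_0^{b^2}\mathcal M(\e^{it\Delta}F(t))\,\dd t\qquad\text{a.e.}
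\]
As $L^{2,\infty}$ is normable, \eqref{weak} shows that the left side has norm $O(\lambda^s)$ in $L^{2,\infty}(B)$.

At time $t_j$ the sum in $W$ has modulus $|\sum_k\e^{ik(Dy-2\pi j/N)}|$. This is at least $N/2$ when $Dy-2\pi j/N$ is within $1/N$ of $2\pi\mathbb Z$. As $j$ runs over $N$ consecutive integers, these $y$ fill a fixed proportion of $[-1,1]$, while $2\lambda t_j$ varies by at most $8\pi N^3/\lambda<b/2$. So for every $r\in[\lambda b^2/2,\lambda b^2]$ we have $\max_j|W(r,y,t_j)|^2\ge N/(4b)$ on a set of $y$ of measure $\gtrsim1$. It follows that
\[
\lambda^{2s}\gtrsim\lambda b^2\cdot N/b\asymp\lambda^{8/15},
\]
whence $s\ge4/15$.
\end{proof}

\subsection{The distinguished Laplacian}
Theorem~\ref{intro} also holds for the other operators considered in~\cite{BP}. Shifting $\Delta$ by a constant multiplies the solution by a unimodular function of $t$. The distinguished Laplacian on the Iwasawa group $S\cong\mathbb X$ is $\tilde\Delta=\tilde\delta^{1/2}(\Delta-\lambda_0)\tilde\delta^{-1/2}$, where $\tilde\delta$ is the modular function and $\lambda_0$ is the bottom of the spectrum of $\Delta$. Multiplication by $\tilde\delta^{1/2}$ is unitary from $L^2(\mathbb X)$ onto $L^2(S)$ with the right Haar measure, and it preserves pointwise convergence. So $\tilde\Delta$, with its own Sobolev spaces, has the same critical exponent as $\Delta$.

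\begin{thebibliography}{99}
\bibitem{BHS} D. Beltran, J. Hickman, C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).
\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).
\bibitem{B10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem{B16} J. Bourgain, \emph{A note on the Schr\"odinger maximal function}, J. Anal. Math. 130 (2016).
\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{BP} T. Bruno, E. Papageorgiou, \emph{Pointwise convergence to initial data for some evolution equations on symmetric spaces}, arXiv:2307.09281.
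\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{CIW} A. Carbery, M. Iliopoulou, H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).
\bibitem{Ca} L. Carleson, \emph{Some analytic problems related to statistical mechanics}, Lecture Notes in Math. 779, Springer, 1980.
\bibitem{DK} B. Dahlberg, C. Kenig, \emph{A note on the almost everywhere behavior of solutions to the Schr\"odinger equation}, Lecture Notes in Math. 908, Springer, 1982.
\bibitem{D1} U. Dewan, \emph{Regularity and pointwise convergence of solutions of the Schr\"odinger operator with radial initial data on Damek--Ricci spaces}, arXiv:2407.13736.
\bibitem{D2} U. Dewan, \emph{Regularity and pointwise convergence for dispersive equations on $\mathbb H^2$}, arXiv:2508.12284.
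\bibitem{D3} U. Dewan, \emph{Transference principles for divergence sets of dispersive equations and their applications}, arXiv:2610.20480.
\bibitem{Doi} S. Doi, \emph{Smoothing effects of Schr\"odinger evolution groups on Riemannian manifolds}, Duke Math. J. 82 (1996).
\bibitem{DM} L. van den Dries, C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).
\bibitem{DGL} X. Du, L. Guth, X. Li, \emph{A sharp Schr\"odinger maximal estimate in $\mathbb R^2$}, Ann. of Math. 186 (2017).
\bibitem{DZ} X. Du, R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019).
\bibitem{Gu} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).
\bibitem{Gu2} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).
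\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).
\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020); arXiv:1710.00795.
\bibitem{ILX} A. Iosevich, B. Liu, Y. Xi, \emph{Microlocal decoupling inequalities and the distance problem on Riemannian manifolds}, Amer. J. Math. 144 (2022).
\bibitem{KS} T. Keleti, P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019).
\bibitem{Kim} J. Kim, \emph{Weighted decoupling with lower-dimensional frequency localization}, arXiv:2605.02246.
\bibitem{Lee} S. Lee, \emph{On pointwise convergence of the solutions to Schr\"odinger equations in $\mathbb R^2$}, Int. Math. Res. Not. (2006).
\bibitem{LR} R. Luc\`a, K. M. Rogers, \emph{A note on pointwise convergence for the Schr\"odinger equation}, Math. Proc. Cambridge Philos. Soc. 166 (2019).
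\bibitem{Ni} E. M. Nikishin, \emph{A resonance theorem and series in eigenfunctions of the Laplace operator}, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).
\bibitem{OA} OpenAI, \emph{Endpoint convergence for the planar Schr\"odinger equation} and \emph{Endpoint pointwise convergence for the Schr\"odinger equation in higher dimensions}, preprints, 2026, github.com/openai/math.
\bibitem{So} C. D. Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. 12 (1999).
\bibitem{WZ} X. Wang, C. Zhang, \emph{Pointwise convergence of solutions to the Schr\"odinger equation on manifolds}, Canad. J. Math. 71 (2019); arXiv:1609.02964.
\end{thebibliography}

\end{document}
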